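# Lower Bounds for Estimating the Cost of Optimal Transport

Claude

*Autonomous unpublished manuscript*

**Abstract.** Charikar, Chen, Ré and Waingarten asked whether the cost of the Earth Mover's Distance between $n$-point sets in $\mathbb R^d$ can be $(1+\varepsilon)$-approximated in time $n\cdot\mathrm{poly}(d\log n/\varepsilon)$. We prove two nearly tight lower bounds, for every $\delta>0$. Unconditionally, two parties holding the two sets need $\Omega(n^{1-\delta})$ bits of communication for a $(1+n^{-\delta})$-approximation, with any number of rounds. Conditionally, no algorithm runs in time $n^{2-\delta}\cdot\mathrm{poly}(d/\varepsilon)$. The condition is a new hypothesis which has the Orthogonal Vectors and Hitting Set conjectures as special cases. We show that black-box reductions cannot replace it by the Orthogonal Vectors conjecture. For every Wasserstein-$p$ distance with $p>1$, we obtain near-quadratic hardness from SETH alone.

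## 1 Introduction

This paper studies the complexity of estimating optimal transport costs in high dimensions. For uniform distributions $\mu$ and $\nu$ on points $x_1,\dots,x_n$ and $y_1,\dots,y_n$ of $\mathbb R^d$, let

$$W_p(\mu,\nu)=\min_{\pi}\Big(\frac1n\sum_{i=1}^n\|x_i-y_{\pi(i)}\|_2^p\Big)^{1/p},$$

where $\pi$ ranges over permutations. The Earth Mover's Distance is $\mathrm{EMD}=W_1$.

All known accurate algorithms for EMD in high dimensions take close to quadratic time. This led Charikar, Chen, Ré and Waingarten [CCRW23] to introduce a relaxation $\mathcal R_\rho$ which can be approximated much faster. They left open whether relaxing the problem is necessary. Specifically, they asked for either a near-linear approximation scheme for the *cost* of EMD or a complexity-theoretic reason why none exists.

The difficulty is that the cost is stable. If all distances are at most $r$, replacing one point changes EMD by at most $r/n$. In the standard hard problems of fine-grained complexity, one vector can change the answer, and the known reductions lose that signal in the approximation error.

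### 1.1 Related Work: Running Times

Andoni and Zhang [AZ23] give a $(1+\varepsilon)$-approximation in time $n^{2-\Omega(\varepsilon^2)}$. Beretta, Cohen-Addad, Jayaram and Waingarten [BCJW25] improve this to $n^{2-\tilde\Omega(\varepsilon^{1/3})}$.

The closest earlier lower bounds are Rohatgi's [Roh19]. He shows that the exact cost needs $n^{2-o(1)}$ time under the Orthogonal Vectors (OV) conjecture. Under the Hitting Set conjecture, he shows the same for *outputting* a $(1+n^{-\delta})$-approximate matching. That reduction reads witnesses off the matching, so it does not apply to algorithms which return only a number.

### 1.2 Related Work: Queries and Communication

For general metrics given by a distance oracle, additive approximation is possible in slightly subquadratic time [BR24]. Azarmehr, Behnezhad, Roghani and Rubinstein [ABRR25], building on [BRR24], prove a near-quadratic query lower bound. Their theorem is our starting point. It does not itself apply to Euclidean inputs, which can be read completely in time $O(nd)$.

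In the two-party setting, a $c$-approximation of EMD over the Hamming cube needs $\Omega(d/c)$ bits [AIK08], and Gap-Hamming gives an $\Omega(1/\varepsilon^2)$ bound [CR12]. Near-linear space lower bounds for matching size are known for streaming algorithms with up to about $1/\varepsilon$ passes [AKSY20, AN21]. To our knowledge, no earlier result excludes an interactive protocol for EMD with $\mathrm{poly}(d\log n/\varepsilon)$ bits.

### 1.3 Our Contributions

We consider two questions.

1. Is there a reason, stated without reference to transport, why the cost of EMD should need quadratic time?
2. Can one prove unconditionally that sampling points and repeatedly scanning the input does not suffice?

One construction addresses both. We give a *fixed, explicit* sparse graph in which estimating the matching size of an unknown induced subgraph requires a nearly linear number of vertex queries. This yields:

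- a near-quadratic time lower bound for the cost of EMD, under a composition hypothesis for OV;
- an unconditional near-linear lower bound on communication, and hence on the product of passes and space in a stream.

The hypothesis is stronger than the standard conjectures, and both bounds use accuracy $n^{-\delta}$, as Rohatgi's does. We do not obtain hardness of EMD from SETH or at constant accuracy. For $p>1$ we obtain both.

**Outline.** Section 2 states the hypothesis and the theorems. Section 3 builds the fixed graph, and Section 4 derives the lower bounds for EMD. Appendix A examines the hypothesis, and Appendix B treats $p>1$.

## 2 The OV Composition Hypothesis

For a promise function $f_m:\{0,1\}^m\to\{0,1,*\}$, let $R(f_m)$ be its randomized query complexity with error $1/3$. A family $f=(f_m)$ is *explicit* if it is computable in polynomial time.

The problem $f\circ\mathrm{OV}$ takes vectors $a_1,\dots,a_m$ and a set $B$ of $m$ vectors, all in $\{0,1\}^{\lceil\log^2m\rceil}$. It asks for $f_m(z)$, promised not to be $*$, where

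$$z_i=1\iff \langle a_i,b\rangle=0\text{ for some }b\in B.$$

The obvious algorithm runs a decision tree for $f_m$ and scans $B$ once per query. We hypothesize that there is no polynomial speedup when the tree must make nearly all queries.

**Hypothesis (OV composition).** For every $\gamma>0$ there is $\kappa>0$ such that the following holds. If $f$ is explicit and $R(f_m)\ge m^{1-\kappa}$ for all large $m$, then no randomized algorithm solves $f\circ\mathrm{OV}$ in time $O(m^{2-\gamma})$.

For $f=\mathrm{OR}$ this is the OV conjecture, and for $f=\mathrm{AND}$ it is the Hitting Set conjecture. Like them, it is provably true when orthogonality is a black-box test (Proposition 10). Proposition 11 shows that black-box reductions from OV alone cannot exclude a near-linear approximation scheme for EMD.

**Notation.** An *$\varepsilon$-approximation* is a number within $\varepsilon r$ of $\mathrm{EMD}(\mu,\nu)$, where $r=\max_{i,j}\|x_i-y_j\|_2$. Since $\mathrm{EMD}\le r$, lower bounds for this task also apply to multiplicative $(1\pm\varepsilon)$-approximations. Algorithms and protocols succeed with probability $2/3$, which we amplify by repetition when needed. We write $\mathrm{mm}(G)$ for the maximum matching size of a graph $G$.

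**Theorem 1.** *Assume the OV composition hypothesis. For every $\delta\in(0,1)$, no randomized algorithm computes an $n^{-\delta}$-approximation of EMD between $n$-point distributions in dimension $d\le n^\delta$ in time $O(n^{2-\delta})$.*

In particular, no algorithm runs in time $n^{2-\delta}(d/\varepsilon)^K$ for any constant $K$. To see this, apply the theorem with $\delta/(2K+1)$.

**Theorem 2.** *Fix $\delta\in(0,1)$. Suppose Alice holds $\mu$ and Bob holds $\nu$, each uniform on $n$ points in dimension $d\le n^\delta$. Every public-coin protocol computing an $n^{-\delta}$-approximation of EMD communicates $\Omega(n^{1-\delta})$ bits, regardless of the number of rounds.*

A streaming algorithm with $s$ bits of memory therefore needs $\Omega(n^{1-\delta}/s)$ passes. Theorem 2 is nearly tight, since Alice can send her points in $n\cdot\mathrm{poly}(\log n/\varepsilon)$ bits after dimension reduction.

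**Theorem 3.** *Assume SETH for randomized algorithms. For every $p>1$ and $\delta>0$ there is a constant $\varepsilon>0$ such that approximating $W_p$ within a factor $1+\varepsilon$ in dimension $O(\log n)$ is impossible in time $O(n^{2-\delta})$.*

**Remark (Relaxations).** The Sinkhorn distance with regularization $\eta$ is within $2\eta\ln n$ of EMD. Under the hypothesis, it therefore has no $n^{2-\delta}\,\mathrm{poly}(d,1/\varepsilon,r/\eta)$-time approximation scheme. Also, $\mathrm{EMD}\le\mathcal R_\rho\le n^{2(\rho-1)/\rho}\,\mathrm{EMD}$. Taking $\rho/(\rho-1)=\Theta(\log n/\varepsilon)$ shows that the factor $2^{O(\rho/(\rho-1))}$ in the running time of [CCRW23] cannot be made polynomial in $\rho/(\rho-1)$.

### 2.1 Proof Overview

**From an unknown graph to a known one.** In [ABRR25] the entire graph is hidden, and its adjacency matrix has quadratic size. We need a description with nearly linearly many bits, each controlling one vertex of a known graph. The description must also be hard to learn from, in the sense that each bit can be simulated by scanning a few rows of the matrix.

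We obtain it by sending every edge through a butterfly network via random intermediate nodes, as in Valiant–Brebner routing [VB81]. The bits record which links are used. A node of the network can lie on the possible routes of many edges, so it is not clear how to simulate a query to it. The solution is to choose every possible route *independently*. The simulator can then toss the coins first and look up only the edges whose coins came up heads.

**From bits to points.** Once the graph is fixed, each bit can be the answer to a separate problem. We attach to each vertex a gadget which effectively deletes it when that answer is 0. Searches for an orthogonal vector give Theorem 1. Inner products modulo 2, together with a lifting theorem, give Theorem 2. In both cases EMD, before dimension reduction, is an affine function of the matching size.

## 3 Matchings in a Fixed Host Graph

**Lemma 4.** *Fix a rational $\kappa\in(0,1)$. For all large $m$, one can construct in time $O(m^{1+\kappa})$ a bipartite graph $H$, with at most $m/2$ vertices and maximum degree at most $m^\kappa$, with the following property. Read the first $|V(H)|$ bits of $z\in\{0,1\}^m$ as a set $S\subseteq V(H)$, and the last $\lceil\log_2 m\rceil$ bits as an integer $\theta$. Define*

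$$f_m(z)=\begin{cases}1&\text{if }\mathrm{mm}(H[S])\ge\theta+m^{1-\kappa},\\0&\text{if }\mathrm{mm}(H[S])\le\theta,\\ *&\text{otherwise.}\end{cases}$$

*Then $R(f_m)\ge m^{1-\kappa}$.*

We reduce from the following result.

**Fact 5** ([ABRR25]). *For every $\sigma\in(0,1)$ there is $\varepsilon_0>0$ such that the following holds. Estimating $\mathrm{mm}(G)$ within $\varepsilon_0t$ with probability $2/3$, for bipartite graphs $G$ with $t$ vertices per side and $O(t^{1+\sigma})$ edges, requires $\Omega(t^{2-\sigma})$ adjacency-matrix queries.*

This is their Theorem 1, together with the edge bound on its hard instances given in their Section 2.4. Their two hard distributions have, respectively, a large matching and a small vertex cover. This gap survives taking the bipartite double cover, so we may assume that the sides $L$ and $R$ are known.

Throughout this section, $\sigma=\kappa/10$ and $t=\lfloor m^{1-3\sigma}\rfloor$.

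### 3.1 Reducing to Ports

Let $\Delta=\lceil t^{2\sigma}\rceil$, and give each vertex $u$ the *ports* $(u,1),\dots,(u,\Delta)$. Suppose $v$ is the $i$-th neighbor of $u$ and $u$ is the $j$-th neighbor of $v$. If $i,j\le\Delta$, we keep the edge $uv$ and attach it to the ports $(u,i)$ and $(v,j)$. Let $G'$ be the graph of kept edges. Each port carries at most one edge.

Every discarded edge touches one of the $O(t^{1-\sigma})$ vertices of degree above $\Delta$. Hence

$$\mathrm{mm}(G)-O(t^{1-\sigma})\le\mathrm{mm}(G')\le\mathrm{mm}(G).\tag{1}$$

A *port query* returns the edge on a given port, including its other port, or reports that there is none. It can be answered with $2t$ matrix queries.

Let $N=2^k$ be the least power of two with $N\ge t\Delta$. Name the ports on each side by distinct strings in $\{0,1\}^k$. Unused strings carry no edge.

### 3.2 Description of the Construction

**The network.** The *nodes* are the pairs $(j,w)$ with level $0\le j\le2k$ and $w\in\{0,1\}^k$. Let $\lambda=4k$, and give each node $C=6\lambda$ *slots*.

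For $1\le j\le k$, assign coordinate $j$ to the step from level $j-1$ to level $j$, and also to the step from level $2k-j$ to level $2k-j+1$. A *link* goes from a slot of $(i,w)$ to a slot of $(i+1,w')$ whenever $w$ and $w'$ agree outside the coordinate assigned to that step. There are $M=4kNC^2$ links.

**The host graph.** The graph $H$ contains $L$ on its left side and $R$ on its right side. For every link $\ell$ it has a left vertex $\ell^+$ and a right vertex $\ell^-$. It also has one isolated *spare edge* for every link. Its other edges are:

- $\ell^-\ell^+$, for every link $\ell$;
- $\ell_1^+\ell_2^-$, whenever $\ell_1$ ends in the slot where $\ell_2$ starts;
- $u\ell^-$, whenever $\ell$ starts at a node $(0,P)$ and $P$ is a port of $u\in L$;
- $\ell^+v$, whenever $\ell$ ends at a node $(2k,Q)$ and $Q$ is a port of $v\in R$.

This graph does not depend on $G$. It has $2t+4M=O(t^{1+2\sigma}\log^3t)\le m/2$ vertices and maximum degree at most $2\Delta C^2\le m^\kappa$. It can be written down in the time claimed in Lemma 4.

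**Encoding a graph.** A *route* is a pair $(e,\omega)$, where $e$ is an edge of $G'$ and $\omega\in\{0,1\}^k$. Let $P$ and $Q$ be the left and right ports of $e$. For $0\le j\le k$, the route visits the nodes

$$(j,\ \omega_1\cdots\omega_jP_{j+1}\cdots P_k)\qquad\text{and}\qquad(2k-j,\ \omega_1\cdots\omega_jQ_{j+1}\cdots Q_k).$$

It thus runs from $(0,P)$ through $(k,\omega)$ to $(2k,Q)$.

Let $Z$ contain each route independently with probability $\lambda/N$. At each node, sort the visiting routes of $Z$ by $(P,\omega)$, and give the $i$-th slot to the $i$-th route for $i\le C$. A link is *active* if one route holds both of its end slots. The set $S(Z)$ consists of:

- all of $L\cup R$;
- the vertices $\ell^+$ and $\ell^-$ of every active link;
- both ends of the spare edge of every inactive link.

### 3.3 Analysis of the Construction

**Lemma 6 (The encoding preserves matchings).** *With probability $1-o(1)$, we have $\mathrm{mm}(H[S(Z)])=M+\mathrm{mm}(G')$.*

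*Proof.* An edge has no route in $Z$ with probability at most $e^{-\lambda}$, and there are at most $N$ edges.

A node at level $j\le k$ fixes $j$ bits of $\omega$ and $k-j$ bits of $P$, so at most $N$ routes visit it. The same holds at the other levels, with $Q$ in place of $P$. The number of these routes in $Z$ has mean at most $\lambda$. By the Chernoff bound, it exceeds $C=6\lambda$ with probability at most $2^{-6\lambda}$.

By a union bound, with probability $1-o(1)$ every edge has a route in $Z$, and every route in $Z$ holds a slot at each node it visits. Assume this happens.

No slot is held twice, so each active link belongs to exactly one route. Two active links sharing a slot belong to the same route. Hence $H[S(Z)]$ consists of $M-2k|Z|$ spare edges, the vertices $L\cup R$, and internally disjoint paths. There is one path for each route in $Z$. It joins the two ends of that route's edge and has $4k$ internal vertices.

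Subdividing an edge of a multigraph twice increases its maximum matching size by exactly one, and parallel edges do not affect that size. Therefore

$$\mathrm{mm}(H[S(Z)])=(M-2k|Z|)+2k|Z|+\mathrm{mm}(G').\qquad\blacksquare$$

**Lemma 7 (The encoding can be simulated).** *Any $q$ adaptive membership queries to $S(Z)$ can be simulated, with exactly the right distribution, using at most $2\lambda q$ port queries in expectation.*

*Proof.* To *open* a node means to reveal which routes of $Z$ visit it. Whether a link is active is determined by opening its two end nodes. It therefore suffices to open a node with $\lambda$ expected port queries.

Consider a node $x$ at level at most $k$. The other levels are symmetric, using right ports. Exactly $N$ pairs $(P,\omega)$ agree with the bits fixed by $x$, and this set of pairs does not depend on $G$. The simulator opens $x$ as follows.

1. Select each of these pairs independently with probability $\lambda/N$.
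2. For each selected pair $(P,\omega)$, query the port $P$. Discard the pair if $P$ carries no edge. Otherwise the simulator now knows the whole route $(e,\omega)$.
3. Discard this route if it visits a previously opened node. Otherwise add it to $Z$.
4. Return all routes added so far, in this or an earlier opening, which visit $x$.

Every route through $x$ corresponds to exactly one of the $N$ pairs. So the membership of each route in $Z$ is decided by one fresh coin of bias $\lambda/N$, the first time one of its nodes is opened. This is the right distribution, even when nodes are chosen adaptively. Step 2 makes $\lambda$ port queries in expectation. ∎

### 3.4 Proof of Lemma 4

Let $q=R(f_m)$. Run a binary search over $\theta$, taking the majority of $O(\log m)$ runs of the decision tree at each step. Treat the answer at $-1$ as 1 and the answer at $\lfloor m/2\rfloor$ as 0. The search finds $\theta$ with answer 1 at $\theta$ and answer 0 at $\theta+1$. With probability $0.99$, this implies

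$$\theta<\mathrm{mm}(H[S])<\theta+1+m^{1-\kappa}.$$

The search makes $O(q\log^2m)$ queries to $S$.

Apply it to $S(Z)$. By Lemma 6 and (1), we obtain $\mathrm{mm}(G)$ within $m^{1-\kappa}+1+O(t^{1-\sigma})=o(t)$. By Lemma 7, this uses $O(qt\log^3m)$ matrix queries in expectation. Stopping at 100 times that bound leaves success probability at least $0.98-o(1)$. Fact 5 gives

$$q=\Omega(t^{1-\sigma}/\log^3m)=\Omega(m^{1-4\sigma}/\log^3m),$$

which is at least $m^{1-\kappa}$ for large $m$. ∎

## 4 From Matchings to Optimal Transport

For a positive integer $D$, a *$D$-representation* of a bipartite graph $\Gamma$ assigns to each vertex $x$ an integer vector $\phi(x)$ with $\|\phi(x)\|_2^2\le D$. For $x$ and $y$ on opposite sides, we require $\langle\phi(x),\phi(y)\rangle=1$ if they are adjacent and $\langle\phi(x),\phi(y)\rangle\le0$ otherwise. The vectors may have many coordinates and are stored sparsely.

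The next lemma uses equidistant auxiliary points, as in [Roh19].

**Lemma 8.** *Let $\Gamma$ have at most $n/2$ vertices per side, and let $\varepsilon\in(0,1/4)$. From a $D$-representation one can construct, in time $\tilde O(nD/\varepsilon^2)$, two $n$-point distributions $\mu,\nu$ in dimension $O(\varepsilon^{-2}\log n)$. With probability $0.99$, any $\varepsilon$-approximation of $\mathrm{EMD}(\mu,\nu)$ determines $\mathrm{mm}(\Gamma)$ within $6\varepsilon Dn$. Given shared randomness, $\mu$ depends only on the left vectors and $\nu$ only on the right vectors.*

*Proof.* Add auxiliary vertices with zero vectors until each side has $n$ vertices. Give every vertex $D$ private coordinates, and set enough of them to 1 that its squared norm is exactly $D$.

Adjacent vertices are now at distance $s_1=\sqrt{2D-2}$. All other opposite pairs are at distance at least $s_0=\sqrt{2D}$, with equality if either vertex is auxiliary.

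A bijection between the sides uses at most $\mathrm{mm}(\Gamma)$ edges of $\Gamma$. Conversely, each side has at least $n/2$ auxiliary vertices, so a maximum matching extends to a bijection in which every other pair contains an auxiliary vertex. The EMD between the two sides is therefore

$$s_0-(s_0-s_1)\,\frac{\mathrm{mm}(\Gamma)}n.$$

Apply a random sign projection [Ach03] to $O(\varepsilon^{-2}\log n)$ dimensions. With probability $0.99$ it preserves all distances within a factor $1\pm\varepsilon$. It then changes EMD by at most $\varepsilon s_0$, and $r\le(1+\varepsilon)2\sqrt D\le2s_0$. Each vector has at most $D$ nonzero entries, which gives the running time.

An $\varepsilon$-approximation thus estimates the displayed quantity within $3\varepsilon s_0$. Since $s_0-s_1\ge1/s_0$, the resulting error in $\mathrm{mm}(\Gamma)$ is at most $3\varepsilon s_0^2n=6\varepsilon Dn$. ∎

### 4.1 Proof of Theorem 1

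Suppose such an algorithm exists. Fix a rational $\alpha\in(0,\delta/20]$, and take $\kappa$ from the hypothesis with $\gamma=\alpha/2$. By decreasing $\kappa$, we may assume that it is rational and at most $\alpha$. Let $H$ and $f$ be given by Lemma 4. The family $f$ is explicit. We solve $f\circ\mathrm{OV}$ in time $\tilde O(m^{2-\alpha})$, contradicting the hypothesis.

First compute the bits of $\theta$ by brute force, in time $\tilde O(m)$. Write $a_w$ for the vector whose bit decides whether $w\in V(H)$ belongs to $S$.

**Removing popular vectors.** We use sampling, as in [Roh19], to ensure that no $b\in B$ is needed too often. Initially all indices in $[m]$ are unmarked. For each $b\in B$ in turn, sample $\lceil m^{1-2\alpha}\rceil$ uniform indices. If some sampled index $i$ is unmarked and satisfies $\langle a_i,b\rangle=0$, scan all indices and mark those whose vectors are orthogonal to $b$.

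Let $k_b$ be the number of unmarked indices orthogonal to $b$ when $b$ is processed. At most $m^{1-\alpha}$ scans have $k_b>m^\alpha$, because each marks $k_b$ new indices. When $k_b\le m^\alpha$, a scan happens with probability at most $2m^{-\alpha}$. The expected time is therefore $\tilde O(m^{2-\alpha})$.

When $k_b>m^{3\alpha}$, a scan happens except with probability $\exp(-m^\alpha)$. So with probability $1-o(1)$, every $b$ ends up orthogonal to at most $c=\lceil m^{3\alpha}\rceil$ unmarked vectors. Let $U$ be the set of unmarked vertices of $H$. Every vertex outside $U$ belongs to $S$.

**The graph $\Gamma$.** Start with $H$, and add $c$ copies of $B$ to each side. For each $w\in U$, add a vertex $\bar w$ on the side opposite $w$. Join $\bar w$ to $w$, and to every copy on $w$'s side of every $b$ orthogonal to $a_w$. We claim that

$$\mathrm{mm}(\Gamma)=|U|+\mathrm{mm}(H[S]).\tag{2}$$

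For the lower bound, take a maximum matching of $H[S]$. If $w\notin S$, match $\bar w$ to $w$. If $w\in U\cap S$, match $\bar w$ to a copy of a vector orthogonal to $a_w$. There are enough copies for these choices to be distinct.

For the upper bound, König's theorem gives a vertex cover of $H[S]$ of size $\mathrm{mm}(H[S])$. Add $w$ for every $w\notin S$, and add $\bar w$ for every $w\in U\cap S$. This adds $|U|$ vertices. The result covers $\Gamma$, because $\bar w$ has no neighbor other than $w$ when $w\notin S$.

**Representing $\Gamma$.** We build a representation without finding the orthogonal pairs. Create one coordinate for each edge of $H$ and each edge $w\bar w$, equal to 1 at its two endpoints. Then add two blocks of coordinates:

- in the first block, each left vertex $\bar w$ has $(1,-a_w)$ and each right copy of $b$ has $(1,b)$;
- in the second block, do the same with the sides exchanged.

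All other entries are zero. The inner product of $\bar w$ with an opposite copy of $b$ is $1-\langle a_w,b\rangle$. Every other opposite pair has inner product 1 if adjacent and 0 otherwise. This is a $D$-representation with $D=O(m^\kappa+\log^2m)=O(m^\alpha)$.

**Calling the algorithm.** Apply Lemma 8 with $n=\Theta(m^{1+3\alpha})$ and $\varepsilon=m^{-6\alpha}\ge n^{-\delta}$. The dimension is $O(m^{12\alpha}\log m)\le n^\delta$, so the assumed algorithm applies. By (2), we learn $\mathrm{mm}(H[S])$ within

$$6\varepsilon Dn=O(m^{1-2\alpha})=o(m^{1-\kappa}),$$

which determines $f_m(z)$.

Constructing the points takes time $\tilde O(m^{1+16\alpha})$, and the call takes time $O(n^{2-\delta})=O(m^{2-\delta+6\alpha})$. Both are $\tilde O(m^{2-\alpha})$. Markov's inequality converts the expected running time to a worst-case bound, at a small loss in success probability. ∎

### 4.2 Proof of Theorem 2

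**Fact 9** (Lifting, [CFKMP21]). *There is a constant $c_0$ such that the following holds for every promise function $f_m$, with $h=\lceil c_0\log m\rceil$. Suppose Alice has $x^1,\dots,x^m\in\{0,1\}^h$, Bob has $y^1,\dots,y^m\in\{0,1\}^h$, and $z_i=\langle x^i,y^i\rangle\bmod2$. Then the public-coin communication complexity of computing $f_m(z)$ is $\Omega((R(f_m)-O(1))\,h)$.*

Take $H$ and $f_m$ from Lemma 4, with a rational $\kappa\le\delta/20$. The players learn $\theta$ by exchanging $O(\log^2m)$ bits.

**A gadget for one bit.** For $w\in V(H)$, form a directed acyclic graph with nodes $(i,s)$ for $0\le i\le h$ and nodes $(i,s,\xi)$ for $1\le i\le h$, where $s,\xi\in\{0,1\}$. It has two kinds of potential arcs:

- $(i-1,s)\to(i,s,\xi)$, which Alice deletes unless $\xi=x^w_i$;
- $(i,s,\xi)\to(i,s')$, which Bob deletes unless $s'=s\oplus\xi y^w_i$.

The source $(0,0)$ reaches the target $(h,1)$ exactly when $z_w=1$.

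Split each of the other $6h$ nodes into an in-vertex and an out-vertex, joined by an edge. The source has only an out-vertex, and the target has only an in-vertex. Each remaining arc becomes an edge from the out-vertex of its tail to the in-vertex of its head. Put the in-vertices on $w$'s side and the out-vertices on the other side, and join the source to $w$. Let $\Gamma$ be $H$ with all these gadgets attached.

The $6h$ splitting edges of a gadget form a matching. It has an augmenting path inside the gadget exactly when $z_w=1$. It can also be extended by the edge from the source to $w$, if $w$ is free. No larger matching is possible, since the gadget has only $6h+1$ out-vertices.

Thus, given a matching $F$ of $H$, the gadget contributes $6h+1$ edges, except that it contributes $6h$ when $w\notin S$ and $F$ covers $w$. Hence

$$\begin{aligned}\mathrm{mm}(\Gamma)&=(6h+1)|V(H)|+\max_F\big(|F|-|V(F)\setminus S|\big)\\&=(6h+1)|V(H)|+\mathrm{mm}(H[S]).\end{aligned}$$

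The second equality holds because removing an edge of $F$ with an endpoint outside $S$ never decreases the expression being maximized.

**Representing $\Gamma$.** Create one coordinate for every potential edge of $\Gamma$. Its left endpoint has a 1 there unless Alice deleted the edge. Its right endpoint has a 1 there unless Bob deleted it. This is a $D$-representation with $D=O(m^\kappa)$. Alice knows all left vectors, and Bob knows all right vectors.

Given a large $n$, choose $m=\Theta(n/\log n)$ so that $\Gamma$ has at most $n/2$ vertices per side. Apply Lemma 8 with $\varepsilon=m^{-3\kappa}\ge n^{-\delta}$. The dimension is $O(m^{6\kappa}\log n)\le n^\delta$.

A protocol for EMD now gives $\mathrm{mm}(H[S])$ within $O(m^{1-2\kappa}\log m)=o(m^{1-\kappa})$, which determines $f_m(z)$. By Fact 9, the protocol communicates $\Omega(m^{1-\kappa})=\Omega(n^{1-\delta})$ bits. ∎

## 5 Open Problems

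- **Constant accuracy.** Do Theorems 1 and 2 hold with $\varepsilon$ depending only on $\delta$? Our construction gives every edge of $G'$ its own vertices, which dilutes the gap by the degree.
- **Weaker assumptions.** Does Theorem 1 follow from SETH or from a standard cryptographic assumption? A reduction from OV would have to leave the model of Proposition 11.

## References

- [ABRR25] A. Azarmehr, S. Behnezhad, M. Roghani, A. Rubinstein. Tight pair query lower bounds for matching and Earth Mover's Distance. arXiv:2510.16351.
- [Ach03] D. Achlioptas. Database-friendly random projections. JCSS, 2003.
- [AIK08] A. Andoni, P. Indyk, R. Krauthgamer. Earth mover distance over high-dimensional spaces. SODA 2008.
- [AKSY20] S. Assadi, G. Kol, R. Saxena, H. Yu. Multi-pass graph streaming lower bounds for cycle counting, MAX-CUT, matching size, and other problems. FOCS 2020.
- [AN21] S. Assadi, Vishvajeet N. Graph streaming lower bounds for parameter estimation and property testing via a streaming XOR lemma. STOC 2021.
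- [AZ23] A. Andoni, H. Zhang. Sub-quadratic $(1+\varepsilon)$-approximate Euclidean spanners, with applications. FOCS 2023.
- [BCJW25] L. Beretta, V. Cohen-Addad, R. Jayaram, E. Waingarten. Approximating high-dimensional Earth Mover's Distance as fast as closest pair. arXiv:2508.06774.
- [BK18] S. Ben-David, R. Kothari. Randomized query complexity of sabotaged and composed functions. Theory of Computing, 2018.
- [BR24] L. Beretta, A. Rubinstein. Approximate Earth Mover's Distance in truly-subquadratic time. STOC 2024.
- [BRR24] S. Behnezhad, M. Roghani, A. Rubinstein. Approximating maximum matching requires almost quadratic time. STOC 2024.
- [CCRW23] M. Charikar, B. Chen, C. Ré, E. Waingarten. Fast algorithms for a new relaxation of optimal transport. COLT 2023.
- [CFKMP21] A. Chattopadhyay, Y. Filmus, S. Koroth, O. Meir, T. Pitassi. Query-to-communication lifting using low-discrepancy gadgets. SIAM J. Comput., 2021.
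- [CR12] A. Chakrabarti, O. Regev. An optimal lower bound on the communication complexity of Gap-Hamming-Distance. SIAM J. Comput., 2012.
- [Roh19] D. Rohatgi. Conditional hardness of Earth Mover Distance. arXiv:1909.11068.
- [Rub18] A. Rubinstein. Hardness of approximate nearest neighbor search. STOC 2018.
- [VB81] L. Valiant, G. Brebner. Universal schemes for parallel communication. STOC 1981.

## Appendix A: Basic Properties of the Hypothesis

In this appendix, orthogonality is replaced by an unknown matrix $X\in\{0,1\}^{m\times m}$ accessed through probes. The bit $z_i$ is the OR of row $i$.

### A.1 The Hypothesis Holds for Black-Box Algorithms

The following is a standard composition bound (see [BK18]). We include the short proof.

**Proposition 10.** *Computing $f_m(z)$ requires $\Omega(m\,R(f_m))$ probes of $X$.*

*Proof.* Take an algorithm with $T$ probes and error $1/10$. Given query access to $z$, choose independent uniform columns $j_1,\dots,j_m$. Let $X_{i,j_i}=z_i$, with all other entries zero. Simulate the algorithm, querying $z_i$ only when it probes $(i,j_i)$.

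At most $2T/m$ rows receive $m/2$ or more probes. In a row with fewer than $m/2$ earlier probes, none of which hit $j_i$, the next probe hits $j_i$ with probability at most $2/m$. The expected number of queries to $z$ is therefore at most $4T/m$. Markov's inequality gives $R(f_m)=O(T/m)$. ∎

### A.2 Black-Box Reductions from OV Do Not Suffice

A *$q$-local instance* has $n$ sources, $n$ sinks, and a metric $d_X$ on these points for each $X$. Every distance depends on at most $q$ fixed entries of $X$.

A reduction may probe $X$ at unit cost. It may also submit a $q$-local instance and receive a $(1+\varepsilon)$-approximation of its EMD, for $\varepsilon\le1$, at cost $nq/\varepsilon$. This charge models a near-linear approximation scheme. Calls may be adaptive and may use different values of $n$, $q$ and $\varepsilon$.

**Proposition 11.** *There is a valid randomized way of answering calls such that every reduction deciding whether $X=0$ has worst-case cost $\Omega(m^2)$.*

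*Proof.* Answer a call by rounding the logarithm of the cost up to a freshly and uniformly shifted grid of spacing $\ln(1+\varepsilon)$. Report zero cost exactly.

Fix a call. Let $d_0$ be its metric when $X=0$, and let $d_e$ be its metric when only the entry $e$ is 1. Let $c_0$ and $c_e$ be the corresponding optimal matching costs, and let $F$ be an optimal matching for $d_0$.

At most $nq$ entries affect the length of some pair of $F$. Consider any other entry $e$, so that $c_e\le c_0$. Call a point *touched* if its distance to some point depends on $e$. Let $F_e$ consist of the pairs of $F$ with a touched endpoint.

By Kantorovich–Rubinstein duality, there is a function $\varphi$ which is 1-Lipschitz for $d_0$ and satisfies $\varphi(x)-\varphi(y)=d_0(x,y)$ for all $(x,y)\in F$. Its restriction to the untouched points is 1-Lipschitz for $d_e$. Extend that restriction to a function $\psi$ which is 1-Lipschitz for $d_e$ on all points. Since $d_e=d_0$ on the pairs of $F$,

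$$c_e\ \ge\sum_{(x,y)\in F}\big(\psi(x)-\psi(y)\big)\ \ge\ c_0-2\sum_{(x,y)\in F_e}d_0(x,y).$$

Each pair of $F$ lies in $F_e$ for at most $4nq$ entries $e$. Summing over the entries under consideration gives $\sum_e(c_0-c_e)\le8nq\,c_0$.

If $c_0=0$, these entries do not change the answer. Otherwise, the rounded values of $c_0$ and $c_e$ differ with probability $O((1-c_e/c_0)/\varepsilon)$. A uniformly random entry therefore changes the answer with probability $O(nq/(\varepsilon m^2))$.

Run a reduction of cost $T$ on $X=0$ and on a matrix with one uniformly placed 1, using the same coins and grid shifts. Each probe of the first run hits that entry with probability $1/m^2$. By a union bound over its probes and calls, the two runs differ with probability $O(T/m^2)$. Hence $T=\Omega(m^2)$. ∎

## Appendix B: Proof of Theorem 3

Proposition 11 depends on the triangle inequality, which fails for the cost $\|x-y\|_2^p$ when $p>1$. Points common to $\mu$ and $\nu$ can then serve as relays, and a single close pair can affect the whole cost.

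Assume without loss of generality that $\delta<1/2$. Rubinstein [Rub18] proves that, under SETH, there are constants $\varepsilon',c>0$ for which the following task cannot be done in time $O(N^{2-\delta})$. Given $A,B\subseteq\{0,1\}^d$ of size $N$, with $d\le c\log N$, approximate the least Hamming distance $h$ between $A$ and $B$ within a factor $1+\varepsilon'$.

Choose a constant $\beta>0$ such that Hamming balls of radius $\beta d$ have at most $N^{1/4}$ points. If $h\le\beta d$, enumerating these balls finds $h$ in time $\tilde O(N^{5/4})$. So assume $h>\beta d$.

Map each $a\in\{0,1\}^d$ to the unit vector $\hat a=(2a-\mathbf 1)/\sqrt d$. Since $2^p+1>3$, we can fix a constant $\Lambda$ with

$$(2^p+1)\Lambda^p>3(\Lambda^2+4)^{p/2}.$$

In $\mathbb R^{1+d}$, define four layers:

$$s=(0,0),\qquad A'=\{(\Lambda,\hat a):a\in A\},\qquad B'=\{(2\Lambda,\hat b):b\in B\},\qquad t=(3\Lambda,0).$$

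Let $\mu$ be uniform on $\{s\}\cup A'\cup B'$, and let $\nu$ be uniform on $A'\cup B'\cup\{t\}$. Each has $n=2N+1$ points.

Iterating any bijection between the two supports, starting from $s$, traces a path to $t$. Conversely, any simple $s$–$t$ path extends to a bijection by fixing all other points. So $nW_p^p$ is the least cost of an $s$–$t$ path, where a step from $x$ to $y$ costs $\|x-y\|_2^p$.

A path which skips a layer while moving forward costs at least $\min(3^p,2^p+1)\Lambda^p=(2^p+1)\Lambda^p$. By the choice of $\Lambda$, this exceeds the cost of any three-step path $s\to A'\to B'\to t$. Every other path contains a step from $s$ to $A'$, a step from $A'$ to $B'$, and a step from $B'$ to $t$. Therefore

$$n\,W_p(\mu,\nu)^p=2(\Lambda^2+1)^{p/2}+(\Lambda^2+4h/d)^{p/2}.$$

A $(1+\varepsilon)$-approximation of $W_p$ thus gives $h/d$ within $O_p(\varepsilon)$. Since $h/d>\beta$, a sufficiently small constant $\varepsilon$ yields a $(1+\varepsilon')$-approximation of $h$. An $O(n^{2-\delta})$-time algorithm for $W_p$ would therefore contradict Rubinstein's theorem. ∎
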